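\documentclass[aps,preprint]{revtex4-2}
\usepackage{amsmath,amssymb}
\newcommand{\E}{\mathsf{E}}
\newcommand{\Prob}{\mathsf{P}}
\newcommand{\dis}{\mathrm{dis}}
\begin{document}

\title{AN EXACT LIMIT ON DIMENSIONAL REDUCTION\\ IN THE RANDOM-FIELD ISING MODEL}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the susceptibility $\chi$ and the order parameter $m$ of a random-field Ising ferromagnet of $N$ spins obey $\chi\ge {\rm const}\,N^{1/2}m^{3/2}$. The critical exponents therefore satisfy $2\gamma+3\beta\ge d\nu$, which lowers the bound on the hyperscaling violation exponent from $\theta\le d/2$ to $\theta\le d/2-\beta/2\nu$. This halves the range of dimensions $d-\theta$ in which a pure Ising model can share the random-field exponents. In particular it proves that the Parisi-Sourlas dimensional reduction fails in four dimensions.
\end{abstract}

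\maketitle

Whether an Ising magnet in a quenched random field has the critical exponents of a pure magnet of lower dimension is an old question. The model is defined on a $d$-dimensional cubic lattice by
\begin{equation}
H=-\sum_{\langle ij\rangle}S_iS_j-\sum_i h_iS_i ,
\label{RFI}
\end{equation}
where $S_i=\pm1$ and the fields $h_i$ are independent, with a common symmetric distribution. Brackets will denote thermal averages at temperature $T$, and an overbar the disorder average. As Imry and Ma predicted~\cite{IM}, there is an ordered phase for $d\ge3$~\cite{Imbrie,BK} and none for $d\le2$~\cite{AW}.

Perturbation theory to all orders, and the supersymmetry of Parisi and Sourlas, give the exponents of the pure model in dimension $d-2$~\cite{AIM,PS}. For $d=3$ this is disproved by the existence of the ordered phase. No such argument applies to $d=4$, where both models order. There the case against the reduction has rested on simulations~\cite{Mid,F4} and on approximate renormalization-group calculations~\cite{TTB,KRT}. For $d=5$ the simulations are compatible with it~\cite{F5}.

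In the scaling theory of the transition~\cite{BM,Villain,Fisher}, hyperscaling holds with $d$ replaced by $d'=d-\theta$. Jolic\oe ur and Le Guillou~\cite{JLG} found that the exponents in $d=3$ agree within errors with those of the pure model continued to $d'=1.44(10)$, close to the value given by the guess $\theta=d/2$. They proposed that the reduction $d\to d-\theta$ holds in general. The relation $\theta=2-\eta$, which would fix $d'$, is now believed not to be exact~\cite{TBT,F4}. The known bounds~\cite{SS,Villain,Fisher}, in the form used in Ref.~\cite{Mid}, are
\begin{equation}
\frac d2-\frac\beta\nu\le\theta\le\frac d2 .
\label{old}
\end{equation}
They allow the guess $\theta=d/2$. They also allow the Parisi-Sourlas value $\theta=2$ in $d=4$.

In this Letter, we prove a finite-volume inequality that replaces the upper bound in Eq.~(\ref{old}) by $d/2-\beta/2\nu$. It excludes $\theta=d/2$ whenever $\beta>0$, and it shows that the four-dimensional model cannot have the exponents of the two-dimensional pure model. The proof covers the Gaussian, binary and exponential distributions and uses neither replicas nor an expansion. We then draw the consequences for the reduction $d\to d-\theta$.

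Take a periodic cube of side $L$ with $N=L^d$ sites, and set
\begin{equation}
M=\sum_i\langle S_i\rangle,\qquad
\chi_{ij}=\frac{\partial\langle S_i\rangle}{\partial h_j}
=\frac{\langle S_iS_j\rangle-\langle S_i\rangle\langle S_j\rangle}{T},\qquad
X=\sum_{ij}\overline{\chi_{ij}} .
\label{defs}
\end{equation}
By symmetry $\overline M=0$. The order parameter and the connected and disconnected susceptibilities define the exponents through their size dependence at criticality:
\begin{equation}
m_L=\frac{\overline{|M|}}{N}\sim L^{-\beta/\nu},\qquad
\chi_L=\frac XN\sim L^{\gamma/\nu}=L^{2-\eta},\qquad
\chi_L^{\dis}=\frac{\overline{M^2}}{N}\sim L^{4-\overline\eta}.
\label{exps}
\end{equation}
The sign $\sim$ allows factors $L^{o(1)}$. The exponent $\theta=2+\eta-\overline\eta$~\cite{BM} is that of the ratio $\chi_L^{\dis}/\chi_L$. The theorems below do not assume that these exponents exist.

The basic inequality does not depend on the lattice. We prove it for any system of $N$ spins with
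\begin{equation}
H=-\sum_{i<j}J_{ij}S_iS_j-\sum_i(h_i+b_i)S_i,\qquad
J_{ij}=J_{ji}\ge0,\qquad \sum_{i\ne j}J_{ij}+|b_j|\le K .
\label{gen}
\end{equation}
The $b_i$ are fixed fields, which may represent boundary conditions, and $K=2d$ for Eq.~(\ref{RFI}). The $h_i$ are independent and identically distributed. For $T>0$ we ask only that they are not constant. For $T=0$ we ask that they have a bounded, continuous and positive density $p$, and $X$ then denotes its limit as $T\to0$.

\medskip
\noindent{\bf Theorem 1.} {\it There is a constant $C_0$, depending only on $K$, $T$ and the field distribution, such that for all $\lambda>0$}
\begin{equation}
\Prob\big(|M-\overline M|>\lambda\big)\le \frac{C_0\,X}{\lambda^{3/2}} .
\label{main}
\end{equation}

The principle of the proof is to uncover the fields one at a time, in random order, and to follow the conditional average of $M$. Each step is controlled by the response of $M$ to one field. Because the matrix $\chi_{ij}$ is positive semidefinite, few of these responses can be large unless their sum is very large. Martingale fluctuation bounds for this model go back to Ref.~\cite{AW}, and a pathwise analysis in a similar spirit was developed for Boolean functions in Ref.~\cite{EG}. Step 2 is a conditional version of the argument of Schwartz and Soffer~\cite{SS}. We take $T>0$ until the end of the proof.

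{\it Step 1: dependence on one field.} Fix a site $j$ and write $t_w(h)=\tanh[(h+w)/T]$. Summing over all other spins at fixed $S_j$ gives
\begin{equation}
\langle S_j\rangle=t_{w_j}(h_j),\qquad
\langle S_i\rangle=a_{ij}+c_{ij}\,t_{w_j}(h_j),\qquad
\chi_{ij}=c_{ij}\,t'_{w_j}(h_j).
\label{cav}
\end{equation}
Here $a_{ij}\pm c_{ij}$ is the thermal average of $S_i$ given $S_j=\pm1$, and $w_j$ is the effective field exerted on $j$ by the rest of the system and by $b_j$. None of $a_{ij},c_{ij},w_j$ depends on $h_j$. Reversing $S_j$ changes the energy, apart from the term in $h_j$, by at most $2K$, so $|w_j|\le K$. The FKG inequality~\cite{FKG} gives $c_{ij}\ge0$, and $c_{jj}=1$.

Let $\psi(h)$ be $\arctan h$, shifted and rescaled to have mean zero and variance one. Put $q(w)=\overline{t'_w(h)}$, and choose constants $A,B>0$ such that
\begin{equation}
A\,q(w)\ge1,\qquad \overline{\psi(h)\,t_w(h)}\ge B\,q(w)\qquad\text{for all }|w|\le K .
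\label{AB}
\end{equation}
This is possible because $q$ and $\overline{\psi t_w}$ are continuous and positive, the second being the covariance of two strictly increasing functions. The diagonal terms in Eq.~(\ref{cav}) already give
\begin{equation}
X\ge N/A .
\label{diag}
\end{equation}

Now order the sites uniformly at random, independently of the fields. Let $\E$ denote the average over both order and fields. Let $\E_k$ be the average conditioned on the first $k$ sites and on their fields. Let $W_k$ be the set of the $n=N-k$ remaining sites, whose fields are still independent under $\E_k$. Define
\begin{equation}
M_k=\E_kM,\quad \Gamma_{ij}=\E_k\chi_{ij},\quad u_j=\sum_i\Gamma_{ij},\quad
X_k=\sum_ju_j,\quad Y_k=\sum_{j\in W_k}u_j ,
\end{equation}
where the dependence of $\Gamma$ and $u$ on $k$ is understood. The matrix $\Gamma$ has nonnegative entries. It is also symmetric and positive semidefinite, being an average of covariance matrices divided by $T$. Both $M_k$ and $X_k$ are martingales, with $M_0=\overline M$ and $M_N=M$. Since the order is independent of the fields,
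\begin{equation}
\E X_k=X,\qquad \E Y_k=\frac nN\,X .
\label{means}
\end{equation}

{\it Step 2: response of a set to its own fields.} Let $V\subset W_k$ be any set determined by the data uncovered so far, and put $M_V=\sum_{i\in V}\langle S_i\rangle$. For $j\in V$, we average first over $h_j$ and use Eqs.~(\ref{cav}) and (\ref{AB}):
\begin{equation}
\E_k[\psi(h_j)M_V]\ge B\sum_{i\in V}\E_k[c_{ij}\,q(w_j)]=B\sum_{i\in V}\Gamma_{ij}.
\end{equation}
Sum over $j\in V$. The $\psi(h_j)$ are orthonormal and $|M_V|\le|V|$, so the Cauchy-Schwarz inequality gives
\begin{equation}
B\sum_{i,j\in V}\Gamma_{ij}\le|V|^{1/2}\big(\E_kM_V^2\big)^{1/2}\le|V|^{3/2}.
\label{self}
\end{equation}

{\it Step 3: few responses are large.} For $s>0$, take $V=\{j\in W_k:u_j>s\}$ and call its size $v(s)$. Apply the Cauchy-Schwarz inequality for the quadratic form $\Gamma$ to the indicator of $V$ and the constant vector $1$:
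\begin{equation}
s^2v(s)^2\le\Big(\sum_{j\in V}u_j\Big)^2\le X_k\sum_{i,j\in V}\Gamma_{ij}\le\frac{X_k}{B}\,v(s)^{3/2}.
\end{equation}
Thus $v(s)\le X_k^2/(B^2s^4)$. Separating the sites with $u_j\le s$ from the others, we obtain for every $s>0$
\begin{equation}
\sum_{j\in W_k}u_j^2\le sY_k+s^2v(s)+\int_s^\infty2z\,v(z)\,dz\le sY_k+\frac{2X_k^2}{B^2s^2}.
\label{squares}
\end{equation}

{\it Step 4: one increment.} Suppose that the next site to be uncovered is $j$, and put $c_j=\sum_ic_{ij}$. By Eq.~(\ref{cav}), $M_{k+1}-M_k$ equals $f(h_j)$ minus its mean over $h_j$, where $f(h)=\E_k[c_j\,t_{w_j}(h)]$. By Eq.~(\ref{AB}),
\begin{equation}
|f(h)|\le\E_kc_j\le A\,\E_k[c_j\,q(w_j)]=A\,u_j .
\end{equation}
The site $j$ is uniform in $W_k$, hence
\begin{equation}
\E_k(M_{k+1}-M_k)^2\le\frac{A^2}{n}\sum_{j\in W_k}u_j^2 .
\label{incr}
\end{equation}

{\it Step 5: stopping.} Equation (\ref{squares}) contains $X_k^2$, while only the mean of $X_k$ is known. We therefore fix $R>0$ and let $\tau$ be the first $k$ with $X_k>R$, or $\tau=N$ if there is none. Doob's maximal inequality gives $\Prob(\tau<N)\le X/R$. For $k<\tau$ we have $X_k^2\le RX_k$.

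Use Eq.~(\ref{squares}) with $s=s_n=(R/B^2)^{1/3}(N/n)^{1/3}$. The increments of the stopped martingale are orthogonal, so Eqs.~(\ref{means}) and (\ref{incr}) give
\begin{align}
\E(M_\tau-M_0)^2&\le A^2X\sum_{n=1}^N\frac1n\Big(\frac nN\,s_n+\frac{2R}{B^2s_n^2}\Big)\nonumber\\
&=3A^2X\Big(\frac R{B^2}\Big)^{1/3}\sum_{n=1}^N\frac1n\Big(\frac nN\Big)^{2/3}
\le\frac92A^2X\Big(\frac R{B^2}\Big)^{1/3}.
\end{align}
When $\tau=N$ we have $M_\tau=M$. Chebyshev's inequality then yields
\begin{equation}
\Prob\big(|M-\overline M|>\lambda\big)\le\frac XR+\frac{9A^2X}{2\lambda^2}\Big(\frac R{B^2}\Big)^{1/3}.
\end{equation}
The choice $R=B^{1/2}(\lambda/A)^{3/2}$ gives Eq.~(\ref{main}) with $C_0=6A^{3/2}B^{-1/2}$.

Finally let $T\to0$ at fixed $N$. Uniformly in $|w|\le K$, $q(w)$ tends to $2p(-w)$ and $\overline{\psi t_w}$ tends to $\overline{\psi(h)\,{\rm sgn}(h+w)}$. Both limits are continuous and positive, so $A$ and $B$ can be kept fixed. The quantities $M$, $c_j$ and $w_j$ are bounded and converge to their ground-state values. Hence $X=\sum_j\overline{c_j\,q(w_j)}$ converges, and Eq.~(\ref{main}) passes to the limit by Fatou's lemma. This completes the proof.

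For Gaussian fields of variance $\sigma^2$, an integration by parts gives $X=\sigma^{-2}\,\overline{M\sum_jh_j}$, so this limit is the usual ground-state susceptibility.

We now return to the periodic cube. Integrating $\min(1,C_0X\lambda^{-3/2})$ over $\lambda$ gives $\overline{|M|}\le3(C_0X)^{2/3}$. In the other direction, the first inequality of Eq.~(\ref{self}), with $k=0$ and $V$ the whole cube, is the Schwartz-Soffer inequality. For every $L$ we thus have
\begin{equation}
\frac{L^{d/2}}{C_0}\Big(\frac{m_L}{3}\Big)^{3/2}\le\chi_L\le\frac1B\big(\chi_L^{\dis}\big)^{1/2}.
\label{two}
\end{equation}
At $T>0$ one may prefer to define $m_L$ from $\overline{\langle|\sum_iS_i|\rangle}$. This exceeds $\overline{|M|}$ by at most $(TX)^{1/2}$, which by Eq.~(\ref{diag}) only changes the constant on the left.

When $m_L$ stays away from zero, as in the ordered phase, both ends of Eq.~(\ref{two}) are of order $L^{d/2}$. Then $|M|$ is of order $N$ with a probability of order one, while $X$ is of order $N^{3/2}$. The power $3/2$ in Theorem 1 therefore cannot be increased.

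At criticality, the left half of Eq.~(\ref{two}) gives the following.

\medskip
\noindent{\bf Corollary.} {\it Whenever the exponents of $m_L$ and $\chi_L$ exist, they satisfy}
\begin{equation}
2\,\frac\gamma\nu+3\,\frac\beta\nu\ge d .
\label{ineq}
\end{equation}
{\it In $d=4$ they cannot take the values $\beta/\nu=1/8$ and $\gamma/\nu=7/4$ of the two-dimensional pure model. More precisely, for any $\epsilon<1/40$, the bounds $m_L\ge L^{-1/8-\epsilon}$ and $\chi_L\le L^{7/4+\epsilon}$ hold together for at most finitely many $L$.}
\medskip

Indeed, the first of these bounds forces $\chi_L\ge{\rm const}\,L^{29/16-3\epsilon/2}$, and $29/16-3\epsilon/2>7/4+\epsilon$ for $\epsilon<1/40$. The Parisi-Sourlas prediction is thus false in four dimensions, and no scaling hypothesis is needed to reach this conclusion. The old bound $\theta\le d/2$ corresponds to Eq.~(\ref{ineq}) with $4$ in place of $3$, which the two-dimensional exponents satisfy with equality.

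To express the result through $\theta$, suppose that the Binder ratio $U_L=\overline{M^4}/(\overline{M^2})^2$ stays bounded at criticality. This is part of standard finite-size scaling, and the measured limits lie between $1.0$ and about $1.1$ for $d=3,4,5$~\cite{F5}. H\"older's inequality gives $m_L^2\le\chi_L^{\dis}/N\le U_L\,m_L^2$. Hence $2\beta/\nu=d-4+\overline\eta$ and $\theta=d-(2\beta+\gamma)/\nu$, and Eq.~(\ref{two}) becomes
\begin{equation}
\frac d2-\frac\beta\nu\le\theta\le\frac d2-\frac\beta{2\nu}.
\label{window}
\end{equation}
Equivalent forms are
\begin{equation}
0\le2\eta-\overline\eta\le\frac\beta\nu,\qquad\qquad 2-\eta\le\theta\le\frac{d+2-\eta}{3}.
\label{eta}
\end{equation}
In each case the lower bound is that of Ref.~\cite{SS} and the upper bound is new. It has a simple heuristic reading. Only $L^{d-\beta/\nu}$ spins turn over when a critical region is reversed, and the Imry-Ma square root should be taken of this number rather than of the volume.

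The assumption on $U_L$ can be replaced by one on the continuity of the transition. Let $M^+_Q$ and $M^-_Q$ be the values of $M$ in a cube $Q$ of side $\ell$ whose outside neighbors are all fixed to $+1$ or to $-1$. Set $\mu(\ell)=\ell^{-d}\,\overline{M_Q^+}$. Its limit for large $\ell$ is the spontaneous magnetization.

\medskip
\noindent{\bf Theorem 2.} {\it Let $L$ run through the powers of two.}

(i) {\it If $\mu(\ell)\to0$, then $L^{-d/2}\chi_L^{\dis}/\chi_L\to0$.}

(ii) {\it If $\mu(\ell)\le c\,\ell^{-a}$ with $0<a<d/2$, then $\chi_L^{\dis}/\chi_L\le C_\epsilon L^{(d-a)/2+\epsilon}$ for every $\epsilon>0$. Hence $\theta\le(d-a)/2$.}
\medskip

To prove this, integrate Eq.~(\ref{main}) against $2\lambda\,d\lambda$ up to a cutoff $\Lambda$, divide by $X$ and use Eq.~(\ref{diag}):
\begin{equation}
\frac{\chi_L^{\dis}}{\chi_L}=\frac{\overline{M^2}}{X}\le4C_0\Lambda^{1/2}+\frac AN\,\overline{M^2\,\mathbf 1_{|M|>\Lambda}} .
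\label{cut}
\end{equation}
If a cube with periodic or fixed boundary conditions is divided into cubes $Q$ of side $\ell$, the FKG inequality gives
\begin{equation}
\sum_QM_Q^-\le M\le\sum_QM_Q^+ .
\label{sand}
\end{equation}
The terms of each sum are independent, and $M_Q^-$ has the same distribution as $-M_Q^+$.

For (i), fix $\delta>0$ and a power of two $\ell$ with $\mu(\ell)\le\delta$. Hoeffding's inequality applied to Eq.~(\ref{sand}) gives $\Prob(|M|>2\delta N)\le2\exp(-\delta^2N/2\ell^d)$. With $\Lambda=2\delta N$, the last term of Eq.~(\ref{cut}) tends to zero. The upper limit of $L^{-d/2}\chi_L^{\dis}/\chi_L$ is then at most $4C_0(2\delta)^{1/2}$, and $\delta$ is arbitrary.

For (ii), fix $r\ge2$, write $\|Z\|=(\overline{|Z|^r})^{1/r}$, and put $g(\ell)=\|M_Q^+\|$. By the Marcinkiewicz-Zygmund inequality, a sum of $n$ independent copies of a centered variable $Z$ has norm at most $D_r\,n^{1/2}\|Z\|$. For a cube of side $b\ell$ with either boundary condition, Eq.~(\ref{sand}) therefore gives
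\begin{equation}
\|M\|\le2\Big\|\sum_QM_Q^+\Big\|\le2(b\ell)^d\mu(\ell)+4D_r\,b^{d/2}g(\ell).
\label{rec}
\end{equation}
Since $a<d/2$, we can choose a power of two $b$ with $8D_r\,b^{d/2}\le b^{d-a}$. For the $+$ boundary condition, Eq.~(\ref{rec}) shows that $G(\ell)=\ell^{a-d}g(\ell)$ obeys $G(b\ell)\le2c\,b^a+G(\ell)/2$. So $G$ is bounded on the powers of two. For the periodic cube, Eq.~(\ref{rec}) then gives $\|M\|\le{\rm const}\,L^{d-a}$. With $\Lambda=L^{d-a+2\epsilon}$ we find
\begin{equation}
\overline{M^2\,\mathbf 1_{|M|>\Lambda}}\le\|M\|^r\Lambda^{2-r}\le{\rm const}\,L^{2(d-a)-2\epsilon(r-2)} .
\end{equation}
This is bounded if $r$ is large enough, and Eq.~(\ref{cut}) proves (ii).

By part (i), the ratio of the susceptibilities is never proportional to $L^{d/2}$ at a continuous transition. In $d=4$ this again contradicts the Parisi-Sourlas prediction, which is a ratio proportional to $L^2$. For $\beta/\nu<1$, scaling gives $a=\beta/\nu$, and part (ii) reproduces the upper bound of Eq.~(\ref{window}).

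We now turn to the reduction $d\to d'=d-\theta$. Suppose that the random-field model shares the exponents of the pure model in dimension $d'$, and let $x(d')$ be the pure value of $\beta/\nu$. Equation (\ref{window}) gives a condition that involves only the pure model:
\begin{equation}
2d'-2x(d')\le d\le2d'-x(d').
\label{pure}
\end{equation}
For the exactly solved case $d'=2$ it reads $15/4\le d\le31/8$, an interval that contains no integer. For $d=4$, the conformal bootstrap values of $x(d')$~\cite{CMO} confine $d'$ between about $2.07$ and $2.19$. For $d=3$, the value $d'=3/2$ singled out in Ref.~\cite{JLG} can be exact only if $\beta=0$.

Table~\ref{tab} compares Eq.~(\ref{eta}) with the published ground-state estimates~\cite{F3,F4,F5}. The measured $\theta$ lies inside the allowed interval in each dimension. In $d=3$, the value of $\eta$ alone places $d'$ between $1.505$ and $1.515$, up to an error of $0.001$.

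\begin{table}[h]
\caption{Bounds on $\theta$ from Eq.~(\ref{eta}). The measured $\eta$ and $\theta$ are those of Table III of Ref.~\cite{F5}.}
\label{tab}
\begin{ruledtabular}
\begin{tabular}{cccccc}
$d$ & $\eta$ & lower bound & measured $\theta$ & new upper bound & old upper bound\\
\hline
3 & 0.5153(9) & 1.4847(9) & 1.487(1) & 1.4949(3) & 1.5\\
4 & 0.1930(13) & 1.8070(13) & 1.839(3) & 1.9357(4) & 2\\
5 & 0.055(15) & 1.945(15) & 2.00(2) & 2.315(5) & 2.5\\
\end{tabular}
\end{ruledtabular}
\end{table}

Our inequalities do not decide whether the reduction holds for some $d'$ inside the interval (\ref{pure}). On this question we have only numerical evidence, obtained by repeating the comparison of Ref.~\cite{JLG} in $d=4$, where $d'=2.161(3)$. Reference~\cite{CMO} gives the spin and energy dimensions $(x,x_E)=(0.17333(8),1.04435(35))$ at $d'=2.15$ and $(0.19053(8),1.06095(45))$ at $d'=2.2$. Linear interpolation, with $\eta=2x+2-d'$ and $1/\nu=d'-x_E$, gives $\eta=0.193(1)$ and $\nu=0.898(2)$. The random-field values are $\eta=0.1930(13)$ and $\nu=0.8718(58)$. The first exponent agrees to better than one percent, while the second differs by three percent, or about four standard deviations. Taken at face value, these numbers suggest that $d\to d-\theta$ is a very good approximation but not an identity.

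We have thus proved that the exponents of the random-field Ising model obey $2\gamma+3\beta\ge d\nu$. With standard finite-size scaling, any pure model that shares them must have a dimension between $d/2+\beta/2\nu$ and $d/2+\beta/\nu$. With no scaling assumption, the reduction by two dimensions fails in $d=4$.

\end{document}
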